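# Binary black holes in circular orbit in six or more dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct solutions of the vacuum Einstein equations, in every spacetime dimension at least six, which describe two black holes on an exactly circular orbit. A helical Killing field generates both horizons. The metrics are periodic in time, are not stationary, and tend to the Minkowski metric at spatial infinity. We solve the equations in the wave zone with a limiting resolvent, and choose the free scattering data so that the force on each black hole vanishes.

## 1. Introduction

Two Newtonian bodies can circle each other forever. In general relativity they emit gravitational waves and spiral together. Blackburn and Detweiler [BD92, De94] proposed that a circular orbit should still be possible if incoming radiation makes up the loss. Such a spacetime would solve
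$$\operatorname{Ric}(g)=0,\qquad \mathcal L_Kg=0,\tag{1.1}$$
where $K$ is a helical vector field generating the horizons of both black holes. This symmetry is assumed in quasi-equilibrium models of binaries [GGB02], in the periodic standing-wave approximation [An04], and in the first law of binary black hole mechanics [FUS02]. Klein [Kl04] studied the reduced equations and their formal expansions.

To our knowledge, no such spacetime has been shown to exist in any dimension. The field $K$ is timelike near the holes and spacelike far from the axis, so (1.1) reduces to a quasilinear system of mixed type. There are existence results for the linear wave equation [To03] and for particles in scalar gravity [BHS07]. Initial data with several black holes are known [CM03], and Hintz [Hi24] has glued a small black hole along a compact segment of a geodesic. Neither construction gives periodic motion. Moreover, in $3+1$ dimensions a periodic vacuum metric with the fall-off of an isolated system is stationary near infinity [Pa57, GS84, AS18]. One therefore has to allow slowly decaying standing waves.

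We solve the problem in dimension $n+1\ge6$. Our treatment of infinity follows an idea of Zhu [Zh15], who studied eleven dimensional supergravity on $\mathbb H^7\times\mathbb S^4$. There the linearized operator is decomposed along the compact fibre, and the modes on the $L^2$ threshold carry free scattering data. A limiting resolvent then removes the quadratic errors, which decay faster. Here the compact fibre is the time circle. We use this idea, but none of the results of [Zh15].

### 1.1. Helical symmetry

Throughout, $n\ge5$ and $\eta$ is the Minkowski metric on $\mathbb R_t\times\mathbb R^n_x$. Let $\mathcal R_t$ be rotation by the angle $t$ in the $(x_1,x_2)$-plane, and put
$$K=\partial_t+x_1\partial_2-x_2\partial_1 .$$
In the corotating coordinates $(t,\hat x)$, where $\hat x=\mathcal R_{-t}x$, we have $K=\partial_t$. A tensor is called *invariant* if it is preserved by the flow of $K$, by the half-turn $x\mapsto\mathcal R_\pi x$, and by $O(n-2)$ acting on $(x_3,\dots,x_n)$. Invariant tensors descend to $\mathcal C=(\mathbb R/2\pi\mathbb Z)\times\mathbb R^n$.

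### 1.2. Weighted Sobolev spaces

For a function $u$ on $\mathcal C$, let $\bar u$ be its mean in $t$ and let $\tilde u=u-\bar u$. With $\|\cdot\|$ the norm of $L^2(\mathcal C)$, set
$$\begin{aligned}\|u\|_X&=\|\langle x\rangle^{-3/5}\partial\tilde u\|+\|\langle x\rangle^{-1/5}\nabla\bar u\|+\|\langle x\rangle^{-6/5}\bar u\|,\\ \|F\|_Y&=\|\langle x\rangle^{3/5}\tilde F\|+\|\langle x\rangle^{4/5}\bar F\|.\end{aligned}$$
Here $\partial=(\partial_t,\nabla)$. By Wirtinger's inequality, $\|u\|_X$ also controls $\|\langle x\rangle^{-3/5}\tilde u\|$.

Let $Z$ run over the fields $\partial_\alpha$ and $x_i\partial_j-x_j\partial_i$. The spaces $X^N$ and $Y^N$ consist of the functions with $Z^Iu\in X$, respectively $Z^Iu\in Y$, for $|I|\le N$. Tensors are measured by their components in $(t,x)$. Product estimates are proved in Appendix A.

### 1.3. The Schwarzschild–Tangherlini metric

The static black hole of isotropic radius $\rho$ is
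$$g^\rho_S=-\Big(\frac{1-u}{1+u}\Big)^2dT^2+(1+u)^{4/(n-2)}|dz|^2,\qquad u=\Big(\frac\rho{|z|}\Big)^{n-2}.$$
Two such bodies at distance $2d$ have a Newtonian circular orbit of angular velocity $1$ when
$$(2d)^n=4(n-2)\rho^{n-2}.\tag{1.2}$$
We define $d$ by (1.2). As $\rho\to0$ we then have $(\rho/d)^{n-2}\asymp d^2$ and $d^2\ll\rho\ll d$.

### 1.4. Main theorem

**Theorem.** *Let $n\ge5$ and $k\ge2$. For every sufficiently small $\rho>0$ there are a matrix $B=I+o(1)$ and an invariant Lorentzian metric $g$ of class $C^k$ on*
$$M=\{(t,x):\ |B\mathcal R_{-t}x-de_1|>\rho,\ \ |B\mathcal R_{-t}x+de_1|>\rho\}$$
*with the following properties.*

1. $\operatorname{Ric}(g)=0$.
2. *The difference $g-\eta$ and its derivatives up to order $k$ are $O(|x|^{6/5-n/2})$, uniformly in $t$.*
3. *At each of the two removed tubes, $g$ extends smoothly to a bifurcate Killing horizon of $K$ with bifurcation surface $\mathbb S^{n-1}$. Near each horizon, $\rho^{-2}g$ converges to $g_S^1$ as $\rho\to0$.*
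4. *The metric is not stationary: no Killing field is timelike on a whole region $\{|x|>R\}$.*

*Remark.* We do not claim that the ADM mass is finite, and standing waves should make it infinite. The cases $n=3,4$ remain open. There the field generated by the waves is expected to be of long range, and our estimates do not close.

The proof has two parts. In the wave zone, a Morawetz estimate inverts the operator without loss in the nonlinear iteration. This gives horizonless periodic solutions $g_a$, indexed by a wave amplitude $a\in\mathbb R^2$. In the near zone the equations are elliptic, and we insert two black holes into $g_a$. The obstruction is a force in the orbital plane, and we cancel it by the choice of $a$.

Section 2 sets up the gauge. Sections 3 and 4 treat the wave zone and the near zone. In Section 5 we match the two solutions and remove the gauge. We fix $N=k+2n+2$.

## 2. Gauged operator construction

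### 2.1. Gauge condition

Following DeTurck [DT83], for metrics $g$ and $g_0$ put
$$W^\mu=g^{\alpha\beta}\big(\Gamma^\mu_{\alpha\beta}(g)-\Gamma^\mu_{\alpha\beta}(g_0)\big),\qquad Q(g;g_0)=\operatorname{Ric}(g)-\tfrac12\mathcal L_Wg .$$
Then $Q(g_0;g_0)=\operatorname{Ric}(g_0)$, and the principal part of $Q$ is $-\frac12g^{\alpha\beta}\partial_\alpha\partial_\beta(g-g_0)$. On invariant tensors it is elliptic wherever $K$ is timelike. We identify vectors with covectors. If $Q(g;g_0)=0$, the Bianchi identity gives
$$\Box_gW+\operatorname{Ric}_g(W)=0.\tag{2.1}$$

### 2.2. Regularity at a horizon

On tensors with coefficients independent of a time coordinate $T$, make the substitution $dT=-i\,d\tau$. It commutes with $Q$, since $Q$ is covariant under linear changes of coordinates. Real tensors become tensors whose complex conjugate is their pullback by $\tau\mapsto-\tau$. We call these *real* as well. For the elliptic formulation of stationary horizons, compare [AKW12].

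Let $\kappa$ be the surface gravity of $g_S^\rho$, and give $\tau$ the period $2\pi/\kappa$. Then $g_S^\rho$ becomes a smooth Riemannian metric on $M_S=\mathbb R^2\times\mathbb S^{n-1}$. The circles collapse on the *bolt* $\{|z|=\rho\}$.

**Lemma 2.1.** *Let $g$ be a smooth, real, $\tau$-independent tensor near the bolt, close to $g_S^\rho$. Then the corresponding Lorentzian metric extends smoothly to a bifurcate Killing horizon of $\partial_T$.*

*Proof.* Use coordinates $(u_1,u_2)=\varrho(\cos\kappa\tau,\sin\kappa\tau)$ on $\mathbb R^2$ and $\omega$ on the sphere. A smooth rotation-invariant tensor is a combination of $du_1^2+du_2^2$ and of products of the forms $d(\varrho^2)$, $u_1du_2-u_2du_1$ and $d\omega^j$. The coefficients are smooth functions of $(\varrho^2,\omega)$, by Whitney's theorem on even functions.

Put $(X_1,X_0)=\varrho(\cosh\kappa T,\sinh\kappa T)$. The substitution gives
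$$\varrho^2=X_1^2-X_0^2,\quad du_1^2+du_2^2=dX_1^2-dX_0^2,\quad u_1du_2-u_2du_1=i(X_1dX_0-X_0dX_1).$$
So the metric extends smoothly to $X_1=|X_0|$, and it is Lorentzian there by closeness to $g_S^\rho$. The field $\partial_T$ is a boost, and the same formulas show that it is normal to $X_1=\pm X_0$. ∎

## 3. The operator in the wave zone

### 3.1. The outgoing inverse

Write $\Box=-\partial_t^2+\Delta$ and $r=|x|$, and let $\nabla_{\rm ang}$ be the angular part of $\nabla$. Let $\Pi_J$ be the projection to time frequencies $|j|\le J$.

Call $F$ *elementary* if it is a trigonometric polynomial in $t$ with coefficients in $C_c^\infty(\mathbb R^n)$. Such functions are dense in every $Y^m$. For elementary $F$, let $u=GF$ be the solution of $\Box u=F$ whose mean is a Newton potential and whose other modes satisfy the outgoing Sommerfeld condition. The classical asymptotics are
$$\tilde u,\ \partial\tilde u=O(r^{-\frac{n-1}2}),\qquad(\partial_t+\partial_r)\tilde u,\ \nabla_{\rm ang}\tilde u=O(r^{-\frac{n+1}2}),\qquad\nabla^j\bar u=O(r^{2-n-j}).\tag{3.1}$$
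We consider operators $P=\Box+H^{\alpha\beta}\partial_\alpha\partial_\beta$ with $H$ symmetric. The next lemma uses Morawetz's multiplier, in a form close to that of [MS06].

**Lemma 3.1.** *If $\|H\|_{X^{n+1}}$ is small and $F=\Pi_JF$ is elementary, then $u=GF$ satisfies $\|u\|_X\le C\|\Pi_JPu\|_Y$, with $C$ independent of $J$.*

*Proof.* Let $f=1-(1+r)^{-1/5}$ and $q=(n-1)f/2r$. Put $M_0u=u_t+fu_r+qu$. Integration by parts over $\mathcal C$ gives
$$-\int\Box u\,M_0u=\int\frac{f'}2(u_t^2+u_r^2)+\Big(\frac fr-\frac{f'}2\Big)|\nabla_{\rm ang}u|^2-\frac{\Delta q}2u^2 .$$
The boundary term at $r=R$ is $-\frac12\int(u_t+u_r)^2+o(1)$, which tends to zero by (3.1). Since $f$ is concave and $f(0)=0$, we have $f/r\ge f'$ and
$$\Delta(f/r)=f''/r+(n-3)(f'-f/r)/r^2\le0 .$$
Thus the right side controls $\|\langle x\rangle^{-3/5}\partial u\|^2$. Also
$$-\int\Box u\,\langle x\rangle^{-2/5}\bar u=\int\langle x\rangle^{-2/5}|\nabla\bar u|^2-\tfrac12\Delta\big(\langle x\rangle^{-2/5}\big)\bar u^2,$$
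and $-\Delta\langle x\rangle^{-2/5}\gtrsim\langle x\rangle^{-12/5}$. Hence $\mathcal Mu=M_0u+\langle x\rangle^{-2/5}\bar u$ satisfies
$$\|u\|_X^2\lesssim-\int\Box u\,\mathcal Mu .$$
Since $\mathcal M$ commutes with $\Pi_J$, Cauchy–Schwarz gives $|\int Pu\,\mathcal Mu|\lesssim\|\Pi_JPu\|_Y\|u\|_X$.

It remains to estimate $\int H\partial^2u\,\mathcal Mu$. Put $\epsilon=\|H\|_{X^{n+1}}$. By Lemma A.1,
$$|\tilde H|+|\partial\tilde H|\lesssim\epsilon\langle x\rangle^{-7/5},\qquad|\bar H|+|\nabla\bar H|\lesssim\epsilon\langle x\rangle^{-13/10}.$$
Use the identity $H^{\alpha\beta}\partial_\beta u\,\partial_\alpha\partial_\gamma u=\frac12H^{\alpha\beta}\partial_\gamma(\partial_\alpha u\,\partial_\beta u)$ and integrate by parts. This gives
$$\Big|\int H\partial^2u\,M_0u\Big|\lesssim\int(|H|+|\partial H|)\,|\partial u|\,\big(|\partial u|+\langle x\rangle^{-1}|u|\big)\lesssim\epsilon\|u\|_X^2 .$$
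In the pairing with $\langle x\rangle^{-2/5}\bar u$, only $\tilde H\partial^2\tilde u$ and $\bar H\partial^2\bar u$ contribute. After one integration by parts they are bounded by
$$\epsilon\int\big(\langle x\rangle^{-7/5}|\partial\tilde u|+\langle x\rangle^{-13/10}|\nabla\bar u|\big)\langle x\rangle^{-2/5}\big(|\bar u|+|\nabla\bar u|\big)\lesssim\epsilon\|u\|_X^2 .$$
For small $\epsilon$ these terms can be absorbed. ∎

Taking $H=0$, we extend $G$ to a bounded map $Y\to X$. It commutes with $Z$, with $\Pi_J$, with rotations and with time translations. We call $u$ *outgoing* if $u\in G(Y)$, that is, if $\Box u\in Y$ and $u=G\Box u$.

Outgoing functions have two properties that we use below. First, every element of $Y^2$ is outgoing, by density of elementary functions. Second, a weak limit in $X$ of outgoing functions $u_j$ is outgoing, provided $\Box u_j$ is bounded in $Y$.

**Proposition 3.2.** *Let $m\ge2n+2$ and let $\|H\|_{X^m}$ be small.*

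(a) *Every outgoing $u\in X^1$ satisfies $\|u\|_X\lesssim\|Pu\|_Y$.*

(b) *For $F\in Y^m$ there is an outgoing $u\in X^m$ with $Pu=F$ and $\|u\|_{X^m}\lesssim\|F\|_{Y^m}$.*

*Proof.* For $u=GF$ with $F\in\Pi_JY$, the interior estimate for $\Delta$ gives
$$\|\partial u\|_X\le C\|F\|_Y+C_J\|u\|_X,\tag{3.2}$$
with $C$ independent of $J$. By Lemma A.2, $\|H\partial^2u\|_Y\lesssim\epsilon\|\partial u\|_X$, where $\epsilon=\|H\|_{X^m}$. So Lemma 3.1 extends by density to all $F\in\Pi_JY$. Applying it to $\Pi_Ju$ and letting $J\to\infty$ proves (a).

For (b), consider the bounded operators $T_s=1+s\Pi_JH\partial^2G$ on $\Pi_JY^m$, for $0\le s\le1$. Apply Lemma 3.1 to $Z^IGF$ and use the commutator bound of Lemma A.2. This gives
$$\|GF\|_{X^m}\lesssim\|T_sF\|_{Y^m},$$
uniformly in $J$ and $s$. Together with (3.2), it implies $\|F\|_{Y^m}\le C_J\|T_sF\|_{Y^m}$. By the method of continuity, $T_1$ is invertible.

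We thus obtain outgoing $u_J$ with $\Pi_JPu_J=\Pi_JF$, bounded in $X^m$ uniformly in $J$. A weak limit is the required solution. ∎

### 3.2. The nonlinear problem

**Proposition 3.3.** *Let $m\ge2n+2$ and let $\epsilon$ be small. Suppose that $g_0=\eta+h_0$ and $E=\operatorname{Ric}(g_0)-S$ satisfy $\|h_0\|_{X^{m+1}}\le\epsilon$ and $\|E\|_{Y^m}\le\epsilon^2$. Then there is a unique outgoing $w$ with $\|w\|_{X^m}\le\epsilon$ and $Q(g_0+w;g_0)=S$. It has the following properties.*

(a) $\|w\|_{X^m}\lesssim\|E\|_{Y^m}$ *and* $\|w\|_X\lesssim\|E\|_Y$.

(b) *If $h_0$ and $S$ are invariant, so is $w$. If $(h_0,S)$ converges locally uniformly under the stated bounds, then $w$ converges locally in $C^2$.*

(c) *The gauge field $W$ of $g=g_0+w$ is outgoing and lies in $X^1$. Every outgoing covector $V\in X^1$ satisfies $\|V\|_X\lesssim\|\Box_gV+\operatorname{Ric}_g(V)\|_Y$.*

*Proof.* The equation has the form
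$$g^{\alpha\beta}\partial_\alpha\partial_\beta w=2E+\mathcal N(w).$$
Here $\mathcal N$ is a sum of rational functions of $(h_0,w)$, each multiplied by one of $\partial w\partial w$, $\partial h_0\partial w$, $w\partial h_0\partial h_0$ or $w\partial^2h_0$. By Lemma A.2, in the $\epsilon$-ball of $X^m$ we have
$$\|\mathcal N(w)\|_{Y^m}\lesssim\epsilon\|w\|_{X^m},\qquad\|\mathcal N(w)-\mathcal N(w')\|_Y\lesssim\epsilon\|w-w'\|_X .$$
Start from $w_0=0$ and use Proposition 3.2(b) to solve
$$(g_0+w_j)^{\alpha\beta}\partial_\alpha\partial_\beta w_{j+1}=2E+\mathcal N(w_j).$$
By induction, $\|w_j\|_{X^m}\lesssim\|E\|_{Y^m}$. In the equation for $w_{j+1}-w_j$, the change of coefficients produces the term
$$\big((g_0+w_j)^{-1}-(g_0+w_{j-1})^{-1}\big)\partial^2w_j ,$$
whose $Y$-norm is $O(\epsilon)\|w_j-w_{j-1}\|_X$. So the iteration contracts in $X$, by Proposition 3.2(a). The limit is an outgoing solution in $X^m$.

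The same low-norm estimate proves uniqueness and the second bound in (a). The iteration preserves invariance. Continuity follows from weak compactness and uniqueness.

For (c), the covector $W_\mu$ equals $\partial^\alpha w_{\alpha\mu}-\frac12\partial_\mu\operatorname{tr}_\eta w$ plus products which lie in $Y^2$. Both parts are outgoing. The lower order terms of $\Box_g+\operatorname{Ric}_g$ have norm $O(\epsilon)$ as maps $X\to Y$, so Proposition 3.2(a) applies. ∎

### 3.3. Standing waves

For $a\in\mathbb R^2$, let $e_a$ be the $n\times n$ matrix with upper left block $\begin{pmatrix}a_1&a_2\\a_2&-a_1\end{pmatrix}$ and all other entries zero. For $\xi\in\mathbb S^{n-1}$, let $p_\xi$ be the orthogonal projection onto the trace-free symmetric matrices which annihilate $\xi$. Define a spatial tensor by
$$v_a(t,x)=c_n\int_{\mathbb S^{n-1}}p_\xi\big(\mathcal R_te_a\mathcal R_{-t}\big)\cos(2\xi\cdot x)\,d\xi .$$
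By Schur's lemma, we can choose $c_n>0$ so that $v_a(0,0)=e_a$.

The tensor $v_a$ is invariant, transverse and trace-free. It has time frequency $2$, so $\Box v_a=0$. Thus it solves the linearized vacuum equations. By stationary phase $Z^Iv_a=O(r^{-(n-1)/2})$, so $v_a$ lies in every $X^m$.

By Lemma A.2, $\|\operatorname{Ric}(\eta+v_a)\|_{Y^{N+1}}\lesssim|a|^2$. Apply Proposition 3.3 with $m=N+1$, $h_0=v_a$ and $S=0$. By (2.1) and part (c), the gauge field vanishes. For $|a|\le a_0$ we obtain invariant vacuum metrics
$$g_a=\eta+v_a+O(|a|^2)\quad\text{in }X^{N+1}.$$
On $\{|x|\le\frac12\}$ the equation is elliptic. There $g_a$ is smooth, and both the expansion and the continuity in $a$ hold in every $C^m$.

**Lemma 3.4.** *There are coordinates $T=c\,(t+f(\hat x))$ and $z=B\hat x$, with $c>0$, with $f$ a quadratic form and with $B=I+O(|a|)$, in which*
$$g_a=\eta_0+b_a,\qquad\eta_0=-dT^2+|dz|^2,$$
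*and*
$$b_a=\omega_a\,z_2\,dz_1dT+O(|z|^2),\tag{3.3}$$
$$-b_a(\partial_T,\partial_T)=-z_1^2-z_2^2+2e_a(z,z)+O(|a|^2|z|^2+|z|^4).\tag{3.4}$$
*The coordinates respect the symmetries and depend continuously on $a$. The remainders may be differentiated.*

*Proof.* Write $g_a=-\nu^2(dt+\alpha)^2+\gamma$ in corotating coordinates. Invariance under $\hat x\mapsto-\hat x$ makes $\nu$ and the components of $\gamma$ even, and the components of $\alpha$ odd. Take $c=\nu(0)$ and $B=\gamma(0)^{1/2}$. By $O(n-2)$-invariance, the linear part of $\alpha$ is an exact form $df$ plus a multiple of $z_2dz_1$. This gives (3.3).

Up to terms of order $|a|^2$ and $|\hat x|^4$, we have
$$\nu^2=1-\hat x_1^2-\hat x_2^2+e_a(\hat x,\hat x),\qquad\hat x=(I-\tfrac12e_a)z .$$
Substituting and dividing by $\nu(0)^2$ gives (3.4). ∎

Fix $r_0>0$ so small that $b_a$ is small on the ball $\mathbb B=\{|z|\le r_0\}$, and so that the following uniqueness property holds.

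**(U)** *On $T$-independent tensors over $\mathbb B$, the Dirichlet problem has at most one solution for $\Box_{g_a}$ and for the linearization of $Q(\cdot\,;g_a)$ at $g_a$. The same is true for $Q(g;g_a)=S$ among metrics $C^2$-close to $g_a$.*

In each case the difference of two solutions solves a system $g^{ij}\partial_i\partial_j+(\text{bounded lower order terms})$. So (U) follows from Poincaré's inequality when $r_0$ is small.

## 4. Fredholm property of the operator in the near zone

We now use the Euclidean form of Section 2.2. Let $p=de_1$, $\sigma_\pm=|z\mp p|$ and $\sigma=\min(\sigma_+,\sigma_-)$. Let $D$ be the set $\{(\tau,z):z\in\mathbb B,\ \sigma\ge\rho\}$, with the circles over $\sigma=\rho$ collapsed as in $M_S$. All tensors on $D$ are real, independent of $\tau$, and invariant under the half-turn and $O(n-2)$.

We use scale-invariant Hölder norms $\|\cdot\|_{m,\beta}$, defined as the sum of two terms.

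- On $\sigma\ge3\rho$, take the supremum of $\sigma^\beta$ times the $C^{m,1/2}$ norm of the components on balls of radius $\sigma/4$, rescaled to unit size.
- On $\sigma\le4\rho$, take $\rho^\beta$ times the $C^{m,1/2}$ norm on the corresponding fixed piece of $(M_S,g_S^1)$. Here tensors are rescaled so that their components are unchanged.

A further radius $r_1\le r_0/20$ will be chosen in Section 5, and we assume $d\le r_1/10$. Constants are independent of $\rho$, $a$ and $r_1$ unless indicated.

### 4.1. The approximate solution

Fix a smooth cutoff $0\le\chi\le1$ with $\chi=0$ on $[0,2]$ and $\chi=1$ on $[3,\infty)$. Put $\chi_\pm=\chi(\sigma_\pm/\rho)$ and $\zeta=1-\chi(3|z|/r_1)$. Let $h_\pm=g_S^\rho-\eta_0$, centred at $\pm p$. Define
$$g_0=\eta_0+\zeta(\chi_-h_++\chi_+h_-)+\chi_+\chi_-b_a .$$
This is a Schwarzschild metric near each bolt, and it equals $g_a$ for $|z|\ge r_1$.

**Lemma 4.1.** $\|\operatorname{Ric}(g_0)\|_{N,n-1}\le C(r_1)\rho^{n-2}$.

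*Proof.* We may assume $\sigma=\sigma_+$. In scale-invariant norms, $h_\pm=O((\rho/\sigma)^{n-2})$ and $h_-=O(d^2)$. By (3.3), $b_a=O(\sigma+d^2)$. Since $d^2\ll\rho\le\sigma$, both $h_-$ and $b_a$ are $O(\sigma)$.

For $\sigma\le3\rho$, the metric $g_0$ is an $O(\rho)$ perturbation of a Schwarzschild metric, so its Ricci tensor is $O(\rho^{-1})$. For $\sigma\ge3\rho$ and $\zeta=1$, each of $\eta_0+h_+$, $\eta_0+h_-$ and $\eta_0+b_a$ is Ricci flat. So $\operatorname{Ric}(g_0)$ is bounded by $\sigma^{-2}$ times the pairwise products of the three perturbations, which is $O(\rho^{n-2}\sigma^{1-n})$. In the remaining region, $g_0-g_a$ is bounded by $C(r_1)\rho^{n-2}$. ∎

### 4.2. The linearized operator

Write $g_S=g_S^1$ on $M_S$, with spatial coordinate $y$ and $u=|y|^{2-n}$. Let $\Delta_L=\nabla^*\nabla-2\mathring R$ be its Lichnerowicz Laplacian.

We have $\sqrt{\det g_S}\,g_S^{ij}=(1-u^2)\delta^{ij}$. Hence there are $\tau$-independent harmonic functions $Y_j=y_j+O(|y|^{2-n})$. Their Hessians $\psi_j=\nabla^2Y_j$ are trace-free, divergence-free and annihilated by $\Delta_L$. Computing Christoffel symbols gives $\psi_j=\psi_j^0+O(|y|^{-n})$, where
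$$\psi_j^0=-2\,\partial_ju\,d\tau^2-\frac2{n-2}\big(2\,dy_j\,du-\partial_ju\,|dy|^2\big).\tag{4.1}$$
In Appendix B we show that the $\psi_j$ span the decaying $\tau$-independent kernel of $\Delta_L$.

Put $\hat\psi_j=(1-\chi(|y|))\psi_j$. By symmetry and unique continuation,
$$\int\langle\hat\psi_i,\psi_j\rangle=c_0\delta_{ij}\quad\text{with } c_0>0 .$$
For $j=1,2$, let $\Psi_j$ be the pullback of $\hat\psi_j$ by $(\tau,z)\mapsto(\tau,z-p)/\rho$, plus its image under the half-turn. Write $w\perp\Psi$ if the rescaled tensor $w$ near $p$ is $L^2(g_S)$-orthogonal to $\hat\psi_1$ and $\hat\psi_2$. Let $L$ be the linearization of $Q(\cdot\,;g_0)$ at $g_0$.

**Lemma 4.2.** *Let $0<\beta<n-2$ and $0\le m\le N$. For small $\rho$, the problem*
$$Lw=F+\lambda_1\Psi_1+\lambda_2\Psi_2,\qquad w|_{\partial D}=\varphi,\qquad w\perp\Psi$$
*has a unique solution $(w,\lambda)$, and*
$$\|w\|_{m+2,\beta}+\rho^\beta|\lambda|\lesssim\|F\|_{m,\beta+2}+\|\varphi\|_{C^{m+2,1/2}} .$$
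*The same holds for $\Box_{g_0}$ on covectors, without $\lambda$ and without the orthogonality condition.*

*Proof.* The operator is strongly elliptic with scalar symbol, so the problem has index zero. It suffices to prove the estimate.

Suppose it fails. Then along a sequence with $\rho\to0$ and $a$ convergent, the left side equals $1$ and the right side tends to zero.

At scale $\rho$, a subsequence of $\rho^\beta(w,\lambda)$ converges to a solution of
$$\tfrac12\Delta_Lw_\infty=\sum_j\lambda_{\infty,j}\hat\psi_j,\qquad w_\infty=O(|y|^{-\beta}).$$
Pair this equation with $\psi_j$. The boundary term at radius $R$ is $O(R^{-1-\beta})$, so $\lambda_\infty=0$. By Proposition B.1 and $O(n-2)$-invariance, $w_\infty$ is a combination of $\psi_1$ and $\psi_2$. Orthogonality gives $w_\infty=0$.

By Schauder estimates there are therefore points at which $\sigma^\beta|w|\ge c>0$, and at these points $\sigma/\rho\to\infty$. There are two cases.

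If $\sigma\to0$ at these points, we rescale by $\sigma$. We obtain a nonzero componentwise harmonic tensor on $\mathbb R^n$ minus one or two points, bounded by the distance to those points raised to the power $-\beta$. The singularities are removable since $\beta<n-2$. The tensor decays since $\beta>0$. This is impossible.

Otherwise we obtain a nonzero solution of the linearized equation of $g_a$ on $\mathbb B\setminus\{0\}$, with zero boundary values and of size $O(|z|^{-\beta})$. The singularity is again removable, which contradicts (U).

For covectors the proof is the same. A decaying harmonic covector on $M_S$ vanishes by the maximum principle. ∎

**Proposition 4.3.** *Fix $r_1$ and $\Lambda$, and let $\rho$ be small. For $|a|\le a_0$ and $\|\varphi\|_{C^{N+2,1/2}}\le\Lambda\rho^{n-2}$ there is a pair $(w,\lambda)$, depending continuously on $(a,\varphi)$, such that*
$$Q(g_0+w;g_0)=\lambda_1\Psi_1+\lambda_2\Psi_2,\qquad w|_{\partial D}=\varphi,\qquad\|w\|_{N+2,n-3}\le C(r_1,\Lambda)\rho^{n-2}.$$
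*Moreover $w=w'+w''$, where*
$$\|w'\|_{N+2,n-3}\le C(r_1)\rho^{n-2},\qquad\|w''\|_{N+2,1/4}\le C\Lambda\rho^{n-2}.\tag{4.2}$$

*Proof.* Take $\beta=n-3$. On a ball of radius $O(\rho^{n-2})$ in $\|\cdot\|_{N+2,\beta}$, the tensor $w$ is $O(\rho)$ in scale-invariant norms. So the quadratic remainder of $Q$ has Lipschitz constant $O(\rho)$ there. Lemmas 4.1 and 4.2 give the solution by contraction.

Let $w''$ solve the linear problem with $F=0$ and boundary value $\varphi$, and estimate it with $\beta=1/4$. Then $w'=w-w''$ has zero boundary values. Its source is $-\operatorname{Ric}(g_0)$ plus a term of norm at most $C(r_1,\Lambda)\rho^{n-1}$. This gives (4.2). ∎

### 4.3. The force on a black hole

We compute $\lambda$ by an integral over a shell around one hole, in the manner of Einstein, Infeld and Hoffmann [EIH38].

**Proposition 4.4.** *There is a constant $c_*\ne0$, depending only on $n$, such that*
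$$\lambda=c_*\rho d\,\big(a+O(|a|^2)+o(1)\big).$$
*For fixed $r_1$ and $\Lambda$, the term $o(1)$ tends to zero as $\rho\to0$, uniformly in $(a,\varphi)$.*

*Proof.* In this proof the constants in the error terms involving $\rho$ may depend on $r_1$ and $\Lambda$. Put $R=(d/\rho)^{3/4}$. Then
$$R^{2-n}\asymp d^{3/2}=o(d),\qquad\rho R=o(d).\tag{4.3}$$
Use the coordinate $y=(z-p)/\rho$. On $|y|\le3R$ the rescaled metric is $g_S+h$, where
$$h=\chi(|y|)\,e+w,\qquad e=h_-+b_a .$$
For $j\le2$ we have $|\nabla^jh|\lesssim\rho|y|^{1-j}$ and $|\nabla^jw|\lesssim\rho|y|^{3-n-j}$. For $j\le1$ we have $|\nabla^jW|\lesssim\rho|y|^{2-n-j}$. Let $\operatorname{Ric}'$ be the linearized Ricci operator of $g_S$. The equation becomes
$$\sum_j\lambda_j\hat\psi_j=\operatorname{Ric}'(h)-\tfrac12\mathcal L_Wg_S+O(\rho^2).$$

Pair it with $\theta\psi_j$, where $\theta=1-\chi(|y|/R)$. Recall that $\psi_j=O(|y|^{1-n})$. The last term contributes $O(\rho^2R)$. The gauge term contributes $O(\rho R^{2-n})$, because $\psi_j$ is divergence-free. By (4.3),
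$$c_0\lambda_j=\int\langle h,\Theta_j\rangle+o(\rho d),\qquad\Theta_j=(\operatorname{Ric}')^*(\theta\psi_j).$$
Since $(\operatorname{Ric}')^*\psi_j=0$, the tensor $\Theta_j$ is supported in $2R\le|y|\le3R$, and it is $O(R^{-n-1})$. So $w$ contributes $O(\rho R^{2-n})$.

Now expand $e$ about $p$. Its second derivatives in $z$ are bounded, so the Taylor remainder contributes $O(\rho^2R)$. The tensor $\Theta_j$ has no $d\tau\,dy$ components, and its components are odd in $y$. Therefore the $d\tau\,dy$ part of $e$ and the constant part of $e$ contribute nothing.

What remains is a tensor $\ell$, linear in $y$, whose coefficients are $O(\rho d)$ by (3.3). For this term we may replace $g_S$ by the flat metric and $\psi_j$ by $\psi_j^0$, at the cost of $O(\rho d/R)$.

On flat space,
$$(\operatorname{Ric}')^*\psi=\tfrac12\big(-\Delta\psi+\mathcal L_{\operatorname{div}\psi}\eta_0-(\operatorname{div}\operatorname{div}\psi)\,\eta_0\big).$$
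From (4.1) we get $\operatorname{div}\psi^0_j=-\frac2{n-2}\Delta u\,dy_j$ in the sense of distributions on $\mathbb R^n$. The spatial components then cancel, and
$$(\operatorname{Ric}')^*\psi_j^0=\frac{n-1}{n-2}\,\partial_j\Delta u\;d\tau^2=-(n-1)|\mathbb S^{n-1}|\,\partial_j\delta_0\;d\tau^2 .$$
The flat linearized Ricci tensor of $\ell$ vanishes. So the integral over the shell is minus the pairing of $\ell$ with this distribution. We conclude that
$$\lambda_j=c'\rho\,\partial_{z_j}e_{\tau\tau}(p)+o(\rho d),\qquad c'\ne0 .$$

Finally, $(h_-)_{\tau\tau}=-4(\rho/\sigma_-)^{n-2}+O((\rho/\sigma_-)^{2n-4})$. By (1.2), its gradient at $p$ is $2de_1+O(d^3)$. By (3.4), the gradient of $(b_a)_{\tau\tau}$ at $p$ is
$$-2de_1+4d\,a+O(d|a|^2+d^3).$$
The terms $\pm2de_1$ cancel, and the proposition follows with $c_*=4c'$. ∎

## 5. Solvability of the nonlinear operator

### 5.1. Matching the two zones

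**Proposition 5.1.** *For small $\rho$ there are an amplitude $a=o(1)$ and an invariant metric $g$ on $M$ with $Q(g;g_0)=0$, where $g_0$ is extended by $g_a$ outside $\mathbb B$. On $D$ the metric $g$ is given by Proposition 4.3. For $|z|\ge3r_1$ it equals $g_a+\hat w$, where $\hat w$ is given by Proposition 3.3.*

*Proof.* Consider the convex set
$$\mathcal K=\{(a,\varphi):|a|\le a_0,\ \|\varphi\|_{C^{N+2,1/2}}\le\Lambda\rho^{n-2}\}.$$
For $(a,\varphi)\in\mathcal K$, let $(w,\lambda)$ be as in Proposition 4.3. Put $\chi_1=\chi(|z|/r_1)$, and on $\mathbb B$ set
$$S=Q(g_a+\chi_1w;g_a).$$
This tensor vanishes for $|z|\le2r_1$, since $g_a$ is vacuum. It vanishes for $|z|\ge3r_1$, by the equation for $w$. Extended by zero, it is an invariant tensor on $\mathcal C$.

We have $\|S\|_{Y^N}\le C(r_1,\Lambda)\rho^{n-2}$. By (4.2) and $n\ge5$, we also have
$$\|S\|_Y\le\big(C\Lambda\,r_1^{\,n/2-2-1/4}+C(r_1)\big)\rho^{n-2}\le\big(C\Lambda\,r_1^{1/4}+C(r_1)\big)\rho^{n-2}.$$
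Let $\hat w$ be the outgoing solution of $Q(g_a+\hat w;g_a)=S$ from Proposition 3.3, with $m=N$. Near $|z|=r_0$ this equation is elliptic and homogeneous. So $\varphi'=\hat w|_{\partial D}$ satisfies
$$\|\varphi'\|_{C^{N+3}}\lesssim\|\hat w\|_X\lesssim\|S\|_Y .$$

Define
$$\Phi(a,\varphi)=\Big(a-\frac\lambda{c_*\rho d},\ \varphi'\Big).$$
We choose the constants in the following order.

1. Decrease $a_0$ so that the term $O(|a|^2)$ in Proposition 4.4 is at most $|a|/2$.
2. Choose $r_1$ small, and then $\Lambda$ large, so that $\|\varphi'\|_{C^{N+2,1/2}}\le\Lambda\rho^{n-2}$.
3. Take $\rho$ small.

Then $\Phi$ maps $\mathcal K$ to itself. It is continuous by Propositions 4.3 and 3.3(b), and its image is relatively compact. Schauder's theorem gives a fixed point.

At the fixed point $\lambda=0$, so $a=o(1)$ by Proposition 4.4. The tensors $\chi_1w$ and $\hat w$ solve the same equation on $\mathbb B$ with the same boundary values. By (U) they coincide. Hence $g_0+w$ and $g_a+\hat w$ agree for $3r_1\le|z|\le r_0$, and together they define $g$. ∎

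### 5.2. Elimination of the gauge

**Proposition 5.2.** *If $r_1$ is chosen small enough, the metric of Proposition 5.1 has $W=0$.*

*Proof.* By elliptic regularity, $g$ and $W$ are smooth on $D$, and $W$ satisfies (2.1). As maps between the spaces of Lemma 4.2, the operators $\Box_g+\operatorname{Ric}_g$ and $\Box_{g_0}$ differ by at most $C(r_1,\Lambda)\rho$. Put $\mu=\|W|_{\partial D}\|_{C^{2,1/2}}$. For small $\rho$ we obtain
$$\|W\|_{2,1/4}\lesssim\mu .$$

Let $\chi_2=\chi(|z|/2r_1)$, extended by $1$ outside $\mathbb B$, and let $\hat g=g_a+\hat w$. The covector $\chi_2W$ differs from the gauge field of $\hat g$ by a compactly supported term. So it is outgoing. We have $g=\hat g$ on the support of $\chi_2$. Proposition 3.3(c) now gives
$$\|\chi_2W\|_X\lesssim\|[\Box_g,\chi_2]W\|_Y\lesssim r_1^{1/4}\mu .$$
The interior estimate near $|z|=r_0$ gives $\mu\lesssim\|\chi_2W\|_X$.

These constants are independent of $r_1$. For small $r_1$ it follows that $\mu=0$, and then $W=0$ in both zones. ∎

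### 5.3. Proof of the Theorem

Statement (1) follows from Propositions 5.1 and 5.2. The matrix $B$ is that of Lemma 3.4, and $B=I+o(1)$ because $a=o(1)$. Statement (2) and the $C^k$ regularity follow from Lemma A.1, since $\hat g-\eta\in X^N$. Near each bolt, the rescaled metric is $g_S+O(\rho)$. Since $K=c\,\partial_T$, statement (3) follows from Lemma 2.1.

For (4), we first show that, for small $\rho$, every $O(n-2)$-invariant Killing field is a multiple of $K$.

Rescale $(T,z)$ by $d$. Away from the two lines $z=\pm e_1$, the metric converges smoothly to $\eta_0$ on compact sets. There $w=O(d^3)$, and the curvature of $g_a$ is $O(d^2|a|)=o(d^2)$. Hence $d^{-2}\operatorname{Rm}(g)$ converges to the linearized curvature of two static point masses. The square of that tensor is a positive multiple of
$$\big|\nabla^2\big(|z-e_1|^{2-n}+|z+e_1|^{2-n}\big)\big|^2,$$
which blows up exactly on the two lines.

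Suppose a second such Killing field existed along a sequence $\rho\to0$. Subtract a multiple of $K$ so that its $\partial_T$-component vanishes at the origin, and normalize its $1$-jet there. A subsequence converges to a nonzero Killing field of $\eta_0$. The limit preserves the function above, so it is tangent to both lines. It is also $O(n-2)$-invariant. It is therefore a multiple of $\partial_T$, which contradicts the normalization.

Now suppose some Killing field were timelike on $\{|x|>R\}$. Its average over $O(n-2)$ would also be timelike there, and would be a multiple of $K$. But $K$ is spacelike far out in the $(x_1,x_2)$-plane. This proves (4). ∎

## Appendix A. Product estimates

Let $\Sigma_R=\{|x|=R\}\subset\mathcal C$, with the measure $dt\,d\omega$ of the unit cylinder.

**Lemma A.1.** *For $R\ge1$,*
$$\|\tilde u\|_{L^2(\Sigma_R)}\lesssim R^{\frac35-\frac{n-1}2}\|u\|_X,\qquad\|\bar u\|_{L^2(\Sigma_R)}\lesssim R^{\frac7{10}-\frac{n-1}2}\|u\|_X .$$
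*The same bounds hold pointwise with $\|u\|_{X^n}$ on the right. In particular, the decay is at least $R^{-7/5}$ for $\tilde u$ and $R^{-13/10}$ for $\bar u$.*

*Proof.* Apply the one-dimensional Sobolev inequality on $[R,R+1]$ to $\tilde u$, and on $[R,2R]$ to $\bar u$. For the pointwise bounds, also use the Sobolev inequality on $\Sigma_R$. ∎

**Lemma A.2.** *We have*
$$\begin{aligned}\|u\,\partial v\|_Y&\lesssim\min\{\|u\|_{X^n}\|v\|_X,\ \|u\|_X\|v\|_{X^n}\},\\ \|uF\|_Y&\lesssim\min\{\|u\|_{X^n}\|F\|_Y,\ \|u\|_X\|F\|_{Y^n}\},\\ \|uv\|_X&\lesssim\|u\|_{X^n}\|v\|_X .\end{aligned}$$
*For $m\ge2n+2$, the space $X^m$ is an algebra and $Y^m$ is a module over it. The products $u\,\partial v$ and $\partial u\,\partial v$ are bounded from $X^m\times X^m$ to $Y^m$. For $|I|\le m$,*
$$\|[Z^I,H\partial^2]u\|_Y\lesssim\|H\|_{X^m}\|u\|_{X^m}.$$

*Proof.* On $|x|\le1$, use the ordinary Sobolev inequality. On $|x|\ge1$, estimate $u$ in $L^\infty$ in the radius by Lemma A.1, and the other factor in $L^2$ in the radius. On each $\Sigma_R$, put the factor with $n$ spare derivatives in $L^\infty$. This gives
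$$\tilde u\,\partial\tilde v\in\langle x\rangle^{-4/5}L^2,\qquad\bar u\,\partial\tilde v\in\langle x\rangle^{-7/10}L^2,\qquad u\nabla\bar v\in\langle x\rangle^{-11/10}L^2 .$$
The middle term has mean zero, so all three lie in $Y$. In the same way, $uF\in\langle x\rangle^{-19/10}L^2\subset Y$. The third inequality follows from
$$\|uv\|_X\lesssim\|\partial(uv)\|_Y+\|\langle x\rangle^{-6/5}uv\| .$$

The higher order statements follow from Leibniz's rule, because $[Z,\partial]$ is a constant combination of the $\partial_\alpha$. The commutator is a sum of terms $Z^{I_1}H\,\partial^2Z^{I_2}u$ with $|I_2|\le m-1$ and $|I_1|+|I_2|\le m$. In each term one factor has $n$ derivatives to spare. ∎

## Appendix B. Computation of the kernel

The absence of decaying static perturbations is due to Ishibashi and Kodama [IK03]; see also [GK04]. We prove the version that we need.

**Proposition B.1.** *A $\tau$-independent solution of $\Delta_Lw=0$ on $M_S$ with $w=O(|y|^{-\beta})$, $\beta>0$, is a linear combination of $\psi_1,\dots,\psi_n$.*

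*Proof.* We may assume that $w$ has real components. Since $\Delta|w|\ge-C|y|^{-n}|w|$, comparison gives $w=O(|y|^{2-n})$, with the corresponding bounds on derivatives. The trace and divergence of $w$ are harmonic and decay, so they vanish. Thus $\operatorname{Ric}'(w)=0$.

It suffices to show that $w=\mathcal L_\xi g_S$ away from the bolt, for some $\tau$-independent field $\xi$. Indeed, $\xi$ then satisfies $\nabla^2\xi=\operatorname{Rm}*\xi+\nabla w$, where the last term stands for a linear expression in $\nabla w$. Integrating along curves shows that $\xi$ extends smoothly over the bolt, and that $\xi$ is an affine field plus $o(1)$ at infinity. The affine field is Killing for the flat metric, because $w$ decays. Also $\xi$ is harmonic, because $w$ is trace-free and divergence-free. Subtract a rotation, a multiple of $\partial_\tau$ and a combination of the $\nabla Y_j$. The remainder is harmonic and decays, so it vanishes.

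We may treat separately each parity in $\tau$ and each type of spherical harmonic.

**Odd in $\tau$.** Here $w=2(g_S)_{\tau\tau}\,d\tau\,\alpha$, for a smooth one-form $\alpha$ with $\alpha(\partial_\tau)=0$. The equation implies $\operatorname{div}\big((g_S)_{\tau\tau}\,d\alpha\big)=0$. Pairing with $\alpha$ gives $d\alpha=0$. So $\alpha=df$ and $\xi=f\partial_\tau$.

**Even in $\tau$.** Write static metrics as $e^{2U}d\tau^2+e^{-2U/(n-2)}\gamma$. The vacuum equations give
$$\operatorname{Ric}(\gamma)=c\,dU^2,\qquad c=\frac{n-1}{n-2}.$$
Put $m=n-1$. For $g_S$ we have $\gamma=ds^2+R(s)^2g_{\mathbb S^m}$ and $U'=q_0R^{-m}$, with $q_0\ne0$. The function $R$ tends to zero at the bolt, and $R\sim|y|$ at infinity. Let $H=R'/R$ and $\mu=l(l+m-1)$, where $l$ is the degree of the harmonic.

*Tensor harmonics.* The relative amplitude $\phi$ satisfies $\Delta\phi=\mu\phi/\mathsf r^2$, where $\mathsf r$ is the area radius. It vanishes by the maximum principle.

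*Vector harmonics $V$.* Remove the mixed components by a gauge transformation. Then $\delta\gamma=b(s)R^2\mathcal L_Vg_{\mathbb S^m}$. This vanishes if $V$ is Killing. Otherwise the Codazzi equation gives $b'=0$, so $\delta\gamma=\mathcal L_{bV}\gamma$.

*Scalar harmonics $\mathsf Y$ with $l\ge1$.* After a gauge transformation,
$$\delta\gamma=2\big(A\,ds^2+CR^2g_{\mathbb S^m}\big)\mathsf Y,\qquad\delta U=\phi\,\mathsf Y .$$
The Codazzi and Gauss equations of the spheres read
$$(m-1)(C'-AH)=-cU'\phi,\tag{B.1}$$
$$m(m-1)H(C'-AH)-(m-1)(\mu-m)R^{-2}C=cU'(\phi'-AU').\tag{B.2}$$

For $l=1$ there is enough gauge freedom to arrange $\phi=0$. Since $\mu=m$, the equations give $A=0$ and $C'=0$. This perturbation is generated by a conformal Killing field of the sphere.

For $l\ge2$ the gauge transformation is the Regge–Wheeler one. It is smooth at the bolt and preserves the decay. So $C$ is bounded and is $O(R^{2-n})$ at infinity. The trace-free angular equation is $A=-(m-2)C$. Put $E=R^{m-2}C$. Then (B.1) becomes $cq_0\phi=-(m-1)R^2E'$, and (B.2) becomes
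$$E''+(m+2)HE'=\Big(\frac{\mu-m}{R^2}+\frac{c(m-2)}{m-1}U'^2\Big)E .$$
The coefficient on the right is positive, and $E$ tends to zero at both ends. Hence $E=0$, and so $A=C=\phi=0$.

*The case $l=0$.* A bounded smooth radial field puts $w$ in geodesic gauge from the bolt. By the linearized Birkhoff theorem, the result is a multiple of the derivative of the Schwarzschild family with fixed period of $\tau$. That derivative changes the asymptotic length of the $\tau$-circles. Neither $w$ nor a bounded radial field does so. Hence the multiple is zero. ∎
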